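\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Navier--Stokes equations near Couette flow:\\ preventing blowup by irrational shear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study the unforced three-dimensional Navier--Stokes equations on $\T^2\times\R$ near a Couette flow that is not aligned with the period lattice. For almost every direction of the flow and every $\beta>\frac23$, perturbations of size $\nu^\beta$ in a high Sobolev norm give global smooth solutions which return to the Couette flow. For the aligned flow the threshold is known to be $\nu$, and we show that an exponent $\beta<1$ is possible exactly for the Diophantine directions. It follows that, at fixed viscosity, a sufficiently regular datum of any size has a global smooth solution once a strong enough shear is added to it. For localised data the shear can be chosen with compact support, so that the solution has finite energy. The proof carries the suppression of blowup by mixing, developed for aggregation equations by Kiselev and Xu and by Hopf and Rodrigo, over to an equation in which the mixing flow also stretches the solution.
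\end{abstract}

\section{Introduction}\label{sec:intro}
Can a strong steady flow keep a solution of the three-dimensional Navier--Stokes equations smooth, however large the initial datum, if no force, noise or other term may be added to the equations? The flow must then be a solution itself, and the simplest candidate is Couette flow. Let $(x,y)\in\T^2\times\R$ with $\T=\R/2\pi\Z$. We fix a unit vector $\omega\in\R^2$, identify it with $(\omega,0)\in\R^3$, and put $U=y\,\omega$. The field $U+u$ solves the Navier--Stokes equations with viscosity $\nu\in(0,1]$ if and only if
\begin{equation}\label{eq:NS}
 \partial_tu+U\cdot\nabla u+u_3\,\omega+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,
\end{equation}
where $u_3$ is the component of $u$ in the $y$-direction. We prescribe a divergence-free datum $u(0)=u_0$. The usual choice in the literature is $\omega=(1,0)$. Two features of \eqref{eq:NS} explain why we choose differently.

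\paragraph{Invariant functions and lift-up.}
Write $\bar f$ for the average of $f$ in $x$ and $f_{\neq}=f-\bar f$. The flow of $U$ does not mix functions of $y$ alone. This is harmless, since for square integrable shear flows \eqref{eq:NS} reduces to the heat equation. If $\omega\cdot k=0$ for some $k\in\Z^2\setminus\{0\}$, the functions of $(k\cdot x,y)$ are not mixed either. On these the term $u_3\omega$ causes linear growth up to times of order $\nu^{-1}$, which is the lift-up effect~\cite{EP}. If the slope of $\omega$ is irrational, every mode $k\ne0$ is mixed, although very slowly when $\omega\cdot k$ is small.

\paragraph{Scaling.}
For $A=\nu^{-1}$ the function $w(t)=Au(At)$ solves
\begin{equation}\label{eq:NSA}
 \partial_tw+AU\cdot\nabla w+Aw_3\,\omega+w\cdot\nabla w+\nabla p=\Delta w,\qquad\nabla\cdot w=0 .
\end{equation}
The condition $\|u_0\|\le\nu^\beta$ becomes $\|w_0\|\le A^{1-\beta}$. A stability theorem for \eqref{eq:NS} with $\beta\ge1$ is therefore a small data theorem for \eqref{eq:NSA}. With $\beta<1$ it says that fast shear prevents blowup for data of any size.

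\paragraph{Background and results.}
Kiselev and Xu~\cite{KX} showed that the relaxation enhancing flows of Constantin, Kiselev, Ryzhik and Zlato\v{s}~\cite{CKRZ} prevent blowup in the Keller--Segel model. Hopf and Rodrigo~\cite{HR} extended this to fractional diffusion and to all dimensions, and Bedrossian and He~\cite{BH} studied shear flows. Our strategy comes from~\cite{HR,KX}. One controls the solution on a short time interval and compares it there with a linear evolution. Since the flow has no regular invariant functions other than the trivial ones, the linear evolution relaxes before the interval ends.

For the Navier--Stokes equations the obstacle is that a flow stretches vorticity as well as transporting it; see~\cite[Section~1.2]{FL}. Global regularity for large data has been obtained by changing the equation. One may add a random or deterministic transport term~\cite{FL,FHLN,Ag}, Lie transport noise together with logarithmic hyperdissipation~\cite{ABL}, fast rotation~\cite{BMN}, or odd viscosity~\cite{LLS}.

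For the unmodified equation \eqref{eq:NS}, finding the admissible exponents $\beta$ is the transition threshold problem of~\cite{TTRD}. For $\omega=(1,0)$, Bedrossian, Germain and Masmoudi proved stability at size $\nu^{3/2}$ in Sobolev spaces~\cite{BGM} and at size $\nu$ in Gevrey classes~\cite{BGM1}. Wei and Zhang~\cite{WZ} reached size $\nu$ in $H^2$; see~\cite{CWZ} for a channel. Lift-up makes this exponent optimal. Gevrey perturbations of size up to about $\nu^{2/3}$ were followed in~\cite{BGM2}, but only for a finite time, during which lift-up makes them large. Exponents below $1$ are known when a further physical effect counteracts lift-up, for example stratification~\cite{CDW}. The use of a Diophantine condition against lift-up is due to Liss~\cite{Liss}, who imposed it on the direction of a magnetic field and obtained the exponent $1$ for magnetohydrodynamics. Tilted periodic boxes are common in simulations~\cite{BT}, but we know of no earlier stability theorem for \eqref{eq:NS} with $\beta<1$, for any $\omega$.

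Our first main result (Theorem~\ref{thm:main}) gives stability for every $\beta>\frac23$ and almost every $\omega$, and for some $\beta<1$ whenever $\omega$ is Diophantine. Proposition~\ref{prop:growth} shows that no $\beta<1$ works for any other direction. Our second main result (Theorem~\ref{thm:large}) is the resulting prevention of blowup for arbitrary data, with a version for solutions of finite energy. These results say nothing about the regularity problem without the added shear.

\paragraph{LWP and smoothing.}
In the coordinates $(x-ty\omega,y)$, equation \eqref{eq:NS} is a semilinear parabolic system whose linear part is a Fourier multiplier (see Lemma~\ref{l:modes}). The classical local theory therefore applies. For integer $s\ge5$ and $u_0\in H^s$ there is a unique maximal solution $u\in C([0,T^*);H^s)$. It is smooth for $t>0$, and $T^*=\infty$ if $\|u(t)\|_{H^2}$ is bounded on bounded subsets of $[0,T^*)$. The same holds with $U$ and $\omega$ replaced by zero. All a priori estimates below concern solutions with this regularity.

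\paragraph{Notations.}
For $\zeta=(k,\eta)\in\Z^2\times\R$ we set
\[
 \kappa=\omega\cdot k,\qquad \xi=\xi(t,\zeta)=(k,\eta-\kappa t)\in\R^3 .
\]
We use the Fourier transform that moves with the flow,
\[
 f(t,x,y)=\int\hat f(t,\zeta)\,\e^{\ii\xi(t,\zeta)\cdot(x,y)}\,d\zeta,
\]
where $d\zeta$ is counting measure times Lebesgue measure. Then $\partial_t+U\cdot\nabla$ becomes $\partial_t$, and $\nabla$ becomes $\ii\xi$. Since $\xi$ is additive in $\zeta$, products become convolutions. Moreover $\|f\|_{L^\infty}\le\|\hat f\|_{L^1}$ and $\|f\|_{H^\sigma}\sim\|\la\xi\ra^\sigma\hat f\|_{L^2}$, where $\la z\ra=(1+|z|^2)^{1/2}$. We write $P_\xi$ for the orthogonal projection onto $\xi^\perp$ and $\mathbb P$ for the Leray projection. Constants in $\lesssim$ may depend on fixed parameters, but never on $\nu$ or on the solution.

\paragraph{Outline.}
Section~\ref{sec:aux} treats single Fourier modes. Section~\ref{sec:apriori} contains a priori estimates for the equation linearised at a perturbed Couette flow, valid for every $\omega$. In Section~\ref{sec:prevention} we introduce the Diophantine condition and prove the main results. Appendix~\ref{app:growth} shows that this condition is necessary.

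\section{Auxiliary tools}\label{sec:aux}
For a divergence-free field $V$ we consider the linear problem
\begin{equation}\label{eq:lin}
 \partial_tr+V\cdot\nabla r+r\cdot\nabla V+\nabla p=\nu\Delta r+g,\qquad\nabla\cdot r=0 .
\end{equation}
In this section $V=U$. The first lemma is the classical computation of Kelvin and Orr.

\begin{lemma}[Single modes]\label{l:modes}
If $r$ solves \eqref{eq:lin} with $V=U$, then
\begin{align}
 \partial_t|\hat r|+\nu|\xi|^2|\hat r|&\le|\hat r_3|+|\hat g|,\label{eq:m1}\\
 (\partial_t+\nu|\xi|^2)\big(|\xi|^2\hat r_3\big)&=|\xi|^2(P_\xi\hat g)_3.\label{eq:m2}
\end{align}
Furthermore, for $f\in\mathbb C^3$,
\begin{equation}\label{eq:m3}
 |(P_\xi f)_3|\le\frac{|k|}{|\xi|}|f|,\qquad\text{and}\qquad\int_\R\frac{dt}{|\xi|^2}=\frac{\pi}{|k||\kappa|}\quad\text{if }\kappa\ne0 .
\end{equation}
In particular $\hat r_3=0$ when $k=0$.
\end{lemma}
\begin{proof}
Differentiating $\xi\cdot\hat r=0$ in time gives $\ii|\xi|^2\hat p=\xi\cdot\hat g-2\kappa\hat r_3$. Hence
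\[
 \partial_t\hat r+\nu|\xi|^2\hat r=-\hat r_3\Big(\omega-\frac{2\kappa\xi}{|\xi|^2}\Big)+P_\xi\hat g .
\]
The vector in brackets is a reflection of $\omega$ and has length one, which gives \eqref{eq:m1}. The third component gives \eqref{eq:m2}, because $\partial_t|\xi|^2=-2\kappa\xi_3$. Finally $|P_\xi(0,0,1)|=|k|/|\xi|$, and the integral is elementary.
\end{proof}

The next lemma contains no small divisors. Let $T$ satisfy $\nu T^3\ge1$, and put $\gamma=\gamma(t,\zeta)=T^{-1}+\nu|\xi|^2$. Since $\gamma\ge2(\nu/T)^{1/2}|\xi|$, we have
\begin{equation}\label{eq:gamma}
 \frac1\gamma\le T,\qquad\frac{|\xi|}{\gamma}\le T^2 .
\end{equation}
For $f\in\mathbb C^3$ we define a norm depending on $(t,\zeta)$ by
\[
 [f]=|f|+\frac{|\xi|}{|k|\gamma}\,|(P_\xi f)_3| ,
\]
where the second term is omitted if $k=0$. By \eqref{eq:m3} this term is at most $|f|/\gamma$, so that $[f]\le2T|f|$.

\begin{lemma}[Time integrated bound]\label{l:integrated}
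Let $r$ solve \eqref{eq:lin} with $V=U$ on $[0,t_1]$. Put $\rho=\e^{-t/T}\hat r$ and
\begin{equation}\label{eq:E}
 E(\zeta)=\sup_{[0,t_1]}|\rho|+\int_0^{t_1}\big(\gamma|\rho|+|\rho_3|\big)\,dt .
\end{equation}
Then, with an absolute constant,
\[
 E(\zeta)\lesssim T|\hat r(0,\zeta)|+\int_0^{t_1}\e^{-t/T}[\hat g(t,\zeta)]\,dt .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:m1}, $\partial_t|\rho|+\gamma|\rho|\le|\rho_3|+\e^{-t/T}|\hat g|$. It thus suffices to bound $\int|\rho_3|\,dt$, and we may assume $k\ne0$. By \eqref{eq:m2},
\[
 \rho_3(t)=G(t,0)\hat r_3(0)+\int_0^tG(t,t')\,\e^{-t'/T}(P_\xi\hat g)_3(t')\,dt',\qquad
 G(t,t')=\frac{|\xi(t')|^2}{|\xi(t)|^2}\,\e^{-\int_{t'}^t\gamma}.
\]
In view of \eqref{eq:m3} and \eqref{eq:gamma}, the lemma follows from
\begin{equation}\label{eq:G}
 \int_{t'}^\infty G(t,t')\,dt\lesssim\frac{|\xi(t')|}{|k|\,\gamma(t')} .
\end{equation}
To prove this, let $t''\in(t',\infty]$ be the first time after $t'$ at which $|\xi|=\frac12|\xi(t')|$. On $[t',t'')$ we have $\gamma\ge\frac14\gamma(t')$, so this interval contributes at most $16/\gamma(t')$. If $t''<\infty$, then $\kappa\ne0$ and $t''-t'\ge|\xi(t')|/(2|\kappa|)$. By \eqref{eq:m3} and $\e^{-z}\le1/z$, the remaining times contribute at most
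\[
 \exp\Big(-\frac{\gamma(t')|\xi(t')|}{8|\kappa|}\Big)\frac{\pi|\xi(t')|^2}{|k||\kappa|}\le\frac{8\pi|\xi(t')|}{|k|\gamma(t')} .
\]
As $|\xi|\ge|k|$, this proves \eqref{eq:G}.
\end{proof}

\section{$L^2$ a priori estimates}\label{sec:apriori}
The estimates of this section lose fixed powers of $\nu$. We can afford this, because they will be applied to errors of size $\nu^M$ with $M$ large.

\subsection{A continuation estimate}
All fields $V$ in this paper grow at most linearly in $y$ and have a bounded third component. Cutting off in $y$ therefore shows that $V\cdot\nabla$ does not contribute to $L^2$ energy identities.

\begin{lemma}[$L^2$ controls $H^2$]\label{l:upgrade}
If $\|\nabla V\|_{W^{1,\infty}}\le\Lambda$ and $r$ solves \eqref{eq:lin}, then
\[
 \frac{d}{dt}\|r\|_{H^2}^2+\|r\|_{H^2}^2\lesssim_\Lambda\nu^{-5}\|r\|_{L^2}^2+\nu^{-1}\|g\|_{H^1}^2 .
\]
\end{lemma}
\begin{proof}
For $|\alpha|\le2$ we have $\|[\partial^\alpha,V\cdot\nabla]r\|_{L^2}+\|r\cdot\nabla V\|_{H^1}\lesssim_\Lambda\|r\|_{H^2}$. The $H^2$ energy estimate thus reads
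\[
 \frac12\frac{d}{dt}\|r\|_{H^2}^2+\nu\|r\|_{H^3}^2\lesssim_\Lambda\|r\|_{H^3}\big(\|r\|_{H^2}+\|g\|_{H^1}\big).
\]
By Young's inequality the left-hand side, with $\nu$ replaced by $\nu/2$, is at most $C\nu^{-1}(\|r\|_{H^2}^2+\|g\|_{H^1}^2)$. Since $\|r\|_{H^2}\lesssim\|r\|_{L^2}^{1/3}\|r\|_{H^3}^{2/3}$, we have $(C+1)\nu^{-1}\|r\|_{H^2}^2\le\frac\nu2\|r\|_{H^3}^2+C'\nu^{-5}\|r\|_{L^2}^2$.
\end{proof}

\subsection{Local control}
For $V$ close to $U$ the plain energy estimate allows $r$ to grow like $\e^{Ct}$, which is useless on the time scale $\nu^{-1/3}$ of enhanced dissipation. The following replacement is the central estimate of the paper.

\begin{proposition}[Local $L^2$-control]\label{prop:local}
There is an absolute constant $c_*>0$ with the following property. Let $\nu T^3\ge1$ and $L\ge1$. Let $v$ be divergence-free with
\begin{equation}\label{eq:envelope}
 |\hat v(t,\zeta)|+\la t\ra|\hat v_3(t,\zeta)|\le a(\zeta)\qquad(0\le t\le T),
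\end{equation}
where $a$ is supported in $\{|\zeta|\le L\}$ and
\begin{equation}\label{eq:small}
 L^2T^2\log(2+T)\,\|a\|_{L^1}\le c_* .
\end{equation}
Then every solution of \eqref{eq:lin} with $V=U+v$ on $[0,t_1]\subset[0,T]$ satisfies
\[
 \sup_{[0,t_1]}\|r\|_{L^2}\lesssim T\|r(0)\|_{L^2}+T\int_0^{t_1}\|g\|_{L^2}\,dt .
\]
\end{proposition}
\begin{proof}
We apply Lemma~\ref{l:integrated} with the source $g-r\cdot\nabla v-v\cdot\nabla r$. This source lies in $L^1_tL^2$, so $\|E\|_{L^2}<\infty$ by Minkowski's inequality. Write $\zeta=\zeta'+\zeta''$. One prime denotes evaluation at $\zeta'$ and two primes evaluation at $\zeta''$, while $k,\xi,\gamma$ and $[\,\cdot\,]$ refer to $\zeta$. Then
\[
 \e^{-t/T}(r\cdot\nabla v+v\cdot\nabla r)^{\wedge}(\zeta)=\ii\int\Big((\rho'\cdot\xi'')\,\hat v''+(\hat v''\cdot\xi')\,\rho'\Big)\,d\zeta' .
\]
We claim that for $|\zeta''|\le L$
\begin{equation}\label{eq:claim}
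 \int_0^{t_1}\Big(|\rho'\cdot\xi''|\,[\hat v'']+|\hat v''\cdot\xi'|\,[\rho']\Big)\,dt\lesssim L^2T^2\log(2+T)\,a''E' .
\end{equation}

\emph{The stretching term.} We have $|k''|\le L$ and $|\xi_3''|\le2LT$. By \eqref{eq:gamma} and \eqref{eq:E},
\begin{equation}\label{eq:stretch}
 \int_0^{t_1}|\rho'\cdot\xi''|\,dt\le\int_0^{t_1}\big(L|\rho'|+2LT|\rho_3'|\big)\,dt\le3LTE' .
\end{equation}
Since $[\hat v'']\le2Ta''$, the first term in \eqref{eq:claim} contributes at most $6LT^2a''E'$.

\emph{The transport term.} By \eqref{eq:envelope},
\begin{equation}\label{eq:transport}
 |\hat v''\cdot\xi'|\le a''\Big(|k'|+\frac{|\xi'|}{\la t\ra}\Big).
\end{equation}
The part $|\rho'|$ of $[\rho']$ contributes at most
\[
 2a''\int_0^{t_1}|\xi'||\rho'|\,dt\le2T^2a''\int_0^{t_1}\gamma'|\rho'|\,dt\le2T^2a''E' .
\]
It remains to treat, for $k\ne0$, the part
\[
 J=\frac{|\xi|}{|k|\gamma}\,|(P_\xi\rho')_3| .
\]
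For the second summand in \eqref{eq:transport} we use $J\le|\rho'|/\gamma$ and $|\xi'|\le|\xi|+3LT$. By \eqref{eq:gamma},
\[
 \int_0^{t_1}\frac{|\xi'|}{\la t\ra}J\,dt\le4LT^2\sup|\rho'|\int_0^T\frac{dt}{\la t\ra}\lesssim LT^2\log(2+T)\,E' .
\]
For the first summand we use incompressibility. Since $\xi'\cdot\rho'=0$,
\[
 (P_\xi\rho')_3=\rho_3'-\frac{\xi_3}{|\xi|^2}\,\xi''\cdot\rho' .
\]
Together with $|k'|\le2L|k|$ and \eqref{eq:gamma}, this gives
\[
 |k'|J\le2L\Big(\frac{|\xi|}{\gamma}|\rho_3'|+\frac1\gamma|\xi''\cdot\rho'|\Big)\le2LT^2|\rho_3'|+2LT|\xi''\cdot\rho'| .
\]
By \eqref{eq:E} and \eqref{eq:stretch}, the time integral of this is at most $8L^2T^2E'$. This proves \eqref{eq:claim}.

Lemma~\ref{l:integrated} now yields
\[
 E\lesssim T|\hat r(0)|+T\int_0^{t_1}|\hat g|\,dt+L^2T^2\log(2+T)\,a*E .
\]
We take $L^2$ norms in $\zeta$ and absorb the last term by Young's convolution inequality and \eqref{eq:small}. Since $|\hat r|\le3E$ on $[0,t_1]$, the proposition follows.
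\end{proof}

\section{Prevention of blowup}\label{sec:prevention}
The role played in~\cite{HR,KX} by the absence of regular eigenfunctions is played here by a quantitative form of irrationality.

\begin{definition}\label{def:dioph}
A unit vector $\omega\in\R^2$ is \emph{Diophantine of exponent} $\tau\ge1$ if there is $c_0>0$ such that
\begin{equation}\label{eq:dioph}
 |\omega\cdot k|\ge c_0|k|^{-\tau}
\end{equation}
for all $k\in\Z^2\setminus\{0\}$. We put
\[
 \beta_\tau=\max\Big\{\frac23,\frac{\tau+3}{\tau+6}\Big\}<1 .
\]
\end{definition}

\begin{remarks*}$ $
\begin{enumerate}[(i)]
\item For each $\tau>1$ almost every direction is Diophantine of exponent $\tau$. Directions with quadratic irrational slope, such as $(1,\sqrt2)/\sqrt3$, have exponent $1$. We have $\beta_\tau=\frac23$ for $\tau\le3$.
\item For given $\nu$ we will use \eqref{eq:dioph} only for $0<|k|\le\nu^{-1/9}$. This is a finite set of conditions. It survives small changes of $\omega$ (after halving $c_0$), so it also holds for some rational directions.
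\end{enumerate}
\end{remarks*}

From now on we fix $\tau\geq1$, $c_0>0$ and $\beta\in(\beta_\tau,1)$, and we assume \eqref{eq:dioph} for $0<|k|\le\nu^{-1/9}$. We set
\begin{equation}\label{eq:param}
 \delta=\frac{\beta-\beta_\tau}{10}<\frac1{30},\qquad T=\nu^{-\frac13-\delta}\le\nu^{-\frac12}.
\end{equation}
The words ``$\nu$ small'' refer to a bound that depends only on the fixed parameters.

Our first ingredient is an approximate solution whose dependence on $x$ has disappeared by time $T$. Its leading term is the linear evolution of the low frequencies of $u_0$. Building an approximation of very high order to beat the losses in a crude linear estimate is an idea of Grenier~\cite{Gr}, who used it to prove instability.

\begin{proposition}[Enhanced relaxation]\label{prop:approx}
Let $M\in\mathbb N$ and $s\ge2+M(\tau+1)/\delta$. Suppose that $\nu$ is small and that $\varepsilon:=\|u_0\|_{H^s}\le\nu^\beta$. Then there is a smooth divergence-free field $v$ on $[0,T]$ which solves \eqref{eq:NS} with an additional term $\mathcal R$ on the right-hand side and has the following properties.
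\begin{enumerate}[(i)]
\item The bound \eqref{eq:envelope} holds with $a$ supported in $\{|\zeta|\le L\}$, where $L\ge1$, $L^2\lesssim\nu^{-\delta}$ and $\|a\|_{L^1}\lesssim\nu^{-3\delta}\varepsilon$.
\item $\|u_0-v(0)\|_{H^2}+\sup_{[0,T]}\|\mathcal R\|_{H^1}+\|v_{\neq}(T)\|_{H^2}\lesssim\nu^M\varepsilon$.
\item $\sup_{[0,T]}\big(\|v\|_{L^2}+\|v\|_{L^\infty}\big)\lesssim\varepsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\Gamma=\nu^{-\delta}$, $K=\Gamma^{1/(\tau+1)}$, $N=3M$ and $L=NK$. Then $K^2\le\Gamma$, and $L\le\nu^{-1/9}$ for small $\nu$. Let $u^1$ solve \eqref{eq:lin} with $V=U$, $g=0$ and $\hat u^1(0)=\mathbf 1_{|\zeta|\le K}\hat u_0$. For $2\le n\le N$ let $u^n$ solve \eqref{eq:lin} with $V=U$, zero datum and source
\[
 g^n=-\sum_{i+j=n}u^i\cdot\nabla u^j .
\]
Then $\hat u^n$ is supported in $\{|\zeta|\le nK\}$. We define
\[
 v=\sum_{n\le N}u^n,\qquad\text{so that}\qquad\mathcal R=\sum_{i,j\le N,\ i+j>N}u^i\cdot\nabla u^j .
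\]

\emph{Step 1: the wave vectors.} For $|\zeta|\le L$ and $k\ne0$ we have
\begin{equation}\label{eq:xi}
 c_1\Gamma^{-1}\la t\ra\le|\xi|\lesssim K\la t\ra
\end{equation}
with $c_1=c_1(c_0,\tau,N)>0$. Indeed, $|\kappa|\ge c_0L^{-\tau}$. If $|\kappa|t\ge2L$, then $t\ge2$ and $|\xi|\ge|\kappa|t/2$. Otherwise $t\lesssim\Gamma$, and we use $|\xi|\ge1$. The upper bound is clear, and holds for $k=0$ as well. Let
\[
 D(t)=\exp\big(-\tfrac13c_1^2\,\nu\,\Gamma^{-2}t^3\big).
\]
By \eqref{eq:xi}, $\nu|\xi|^2\ge-D'/D$ for these $\zeta$. Also $D(T)=\exp(-\frac13c_1^2\Gamma)$ is smaller than any power of $\nu$. With $D_k=D$ for $k\ne0$ and $D_0=1$ we define
\[
 a_n(\zeta)=\sup_{0\le t\le T}\frac{|\hat u^n|+\la t\ra|\hat u^n_3|}{D_k(t)} .
\]

\emph{Step 2: the first term.} Let $k\ne0$. By \eqref{eq:m2} and \eqref{eq:xi},
\[
 |\hat u^1_3|\lesssim K^2\Gamma^2\la t\ra^{-2}D(t)|\hat u_0| .
\]
By \eqref{eq:m1}, $\partial_t(|\hat u^1|/D)\le|\hat u_3^1|/D$. For $k=0$ we simply have $|\hat u^1|\le|\hat u_0|$. Hence $a_1\lesssim\Gamma^3|\hat u_0|$. Using \eqref{eq:m3} in place of \eqref{eq:xi}, we also find $\int_0^T|\hat u_3^1|\,dt\le\pi|\zeta||\hat u_0|/|\kappa|$ for $k\neq0$, and so
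\begin{equation}\label{eq:u1}
 |\hat u^1(t,\zeta)|\lesssim\la\zeta\ra^{\tau+1}|\hat u_0(\zeta)| .
\end{equation}

\emph{Step 3: the higher terms.} For $|\zeta'|,|\zeta''|\le L$, the decay of the third component compensates the growth of $\xi''_3$:
\[
 |\hat u^i(\zeta')\cdot\xi''|\le|\hat u^i(\zeta')||k''|+|\hat u_3^i(\zeta')||\xi''_3|\lesssim K\,D_{k'}\,a_i(\zeta').
\]
The left-hand side vanishes if $k'=k''=0$. In all other cases $D_{k'}D_{k''}\le D$. Thus
\begin{equation}\label{eq:bilinear}
 |(u^i\cdot\nabla u^j)^\wedge|\lesssim K\,D(t)\;a_i*a_j .
\end{equation}
Let $b_n=\sum_{i+j=n}a_i*a_j$. For $k\ne0$, \eqref{eq:m2}, \eqref{eq:m3} and \eqref{eq:xi} give
\[
 \frac{|\xi|^2|\hat u^n_3|}{D}\le\int_0^t\frac{|k||\xi||\hat g^n|}{D}\,dt'\lesssim K^3\la t\ra^2b_n ,
\]
and therefore $|\hat u_3^n|\lesssim\Gamma^4D\,b_n$. From \eqref{eq:m1} we conclude, for all $k$, that $a_n\lesssim\Gamma^4Tb_n$.

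The norm $\|\cdot\|=\|\cdot\|_{L^1}+\|\cdot\|_{L^2}$ is submultiplicative under convolution, and $\|\hat u_0\|\lesssim\varepsilon$. By \eqref{eq:param}, $\Gamma^7T\varepsilon\le\nu^{\beta-1/3-8\delta}\le\nu^{1/3}$. Induction on $n$ gives
\begin{equation}\label{eq:an}
 \|a_n\|\lesssim\Gamma^3\varepsilon\,(\Gamma^7T\varepsilon)^{n-1}\le\Gamma^3\varepsilon\,\nu^{(n-1)/3}.
\end{equation}

\emph{Step 4: conclusion.} Property (i) holds with $a=\sum a_n$. Property (iii) follows from \eqref{eq:u1} for $n=1$, since $s\ge\tau+3$, and from \eqref{eq:an} for $n\ge2$, since $\Gamma^3\nu^{1/3}\le1$. For (ii), the choice of $s$ gives $\|u_0-v(0)\|_{H^2}\lesssim K^{2-s}\varepsilon\le\nu^M\varepsilon$. On the support of $\hat{\mathcal R}$ we have $\la\xi\ra\lesssim KT$, so \eqref{eq:bilinear} and \eqref{eq:an} give
\[
 \|\mathcal R\|_{H^1}\lesssim K^2T(\Gamma^3\varepsilon)^2\nu^{(N-1)/3}\le\nu^{N/3}\varepsilon=\nu^M\varepsilon .
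\]
Finally, $\|v_{\neq}(T)\|_{H^2}\lesssim(KT)^2D(T)\Gamma^3\varepsilon\lesssim\nu^M\varepsilon$.
\end{proof}

After time $T$ we are left with a shear flow and a very small error. Our second ingredient is the stability of that shear flow. Case (b) will be needed only for the finite energy result.

\begin{proposition}[Stability of shear flows]\label{prop:shear}
Let $b(t,y)$ be a solution of $\partial_tb=\nu\partial_y^2b$ with $b_3=0$ and $b(0)\in H^\sigma$ for all $\sigma$. Suppose that one of the following holds for all $t\ge0$:
\begin{enumerate}[(a)]
\item $V=U+b$ and $\|b\|_{W^{2,\infty}}\le\nu^{\beta_\tau+\delta}$;
\item $V=b$, $\|\partial_yb\|_{L^\infty}\le1$ and $\|\partial_y^2b\|_{L^\infty}\le\nu/4$.
\end{enumerate}
Let $\nu$ be small, and let $V+r$ solve the Navier--Stokes equations with $r(0)\in H^5$ and $\|r(0)\|_{H^2}\le\nu^9$. Then the solution is global,
\[
 \|\bar r(t)\|_{H^2}+\e^{\nu t/4}\|r_{\neq}(t)\|_{H^2}\le\nu^{-4}\|r(0)\|_{H^2}\qquad(t\ge0),
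\]
and $r(t)\to0$ in $H^2$ as $t\to\infty$.
\end{proposition}
\begin{proof}
The field $r$ solves \eqref{eq:lin} with $g=-r\cdot\nabla r$. As $V$ is independent of $x$, the field $r_{\neq}$ solves \eqref{eq:lin} with source $g_{\neq}$. Recall that $\bar r_3=0$.

\emph{Step 1: the third component.} We have $\Delta p=-2\partial_yV\cdot\nabla r_3+\nabla\cdot g$. Hence $q=\Delta r_3$ satisfies the Orr--Sommerfeld equation
\begin{equation}\label{eq:OS}
 \partial_tq+V\cdot\nabla q-\nu\Delta q=\partial_y^2V\cdot\nabla r_3+\Delta(\mathbb Pg)_3 .
\end{equation}
Let a subscript $k$ denote the part of a function with frequency $k$ in $x$. We claim that for every $k\ne0$
\begin{equation}\label{eq:qk}
 \|q_k(t)\|_{L^2}^2\lesssim\e^{-\nu t}\|q_k(0)\|_{L^2}^2+\nu^{-2}\int_0^t\e^{-\nu(t-t')}\|g_k(t')\|_{H^1}^2\,dt' .
\end{equation}
Since $V_3=0$, the $k$-th part of $\partial_y^2V\cdot\nabla r_3$ has norm at most $\|\partial_y^2V\|_{L^\infty}|k|^{-1}\|q_k\|_{L^2}$.

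Suppose first that $\|\partial_y^2V\|_{L^\infty}\le\nu|k|^3/4$ for all $t$. In case (b) this holds for all $k\ne0$. In case (a) it holds for $|k|\ge k_*:=\nu^{-(1-\beta_\tau)/3}$ and small $\nu$. The energy estimate for \eqref{eq:OS} then gives
\[
 \frac{d}{dt}\|q_k\|_{L^2}^2\le-\frac32\nu\|\nabla q_k\|_{L^2}^2+C\|g_k\|_{H^1}\|\nabla q_k\|_{L^2}\le-\nu\|q_k\|_{L^2}^2+C\nu^{-1}\|g_k\|_{H^1}^2,
\]
which implies \eqref{eq:qk}.

It remains to consider case (a) with $0<|k|<k_*\le\nu^{-1/9}$. Put $\lambda=(\nu\kappa^2)^{1/3}$. We have
\[
 \int_{t'}^{t}|\xi|^2\ge(t-t')+\frac{\kappa^2(t-t')^3}{12},\qquad\e^{-z^3/12}\le4\e^{-z}\quad(z\ge0).
\]
So the propagator of $\partial_t+U\cdot\nabla-\nu\Delta$ on the $k$-th mode has $L^2$ operator norm at most $4\e^{-(\nu+\lambda)(t-t')}$. The two terms of \eqref{eq:OS} which contain $b$ have total norm at most $2\nu^{\beta_\tau+\delta}|k|\|q_k\|_{L^2}$. By \eqref{eq:dioph},
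\[
 \frac{\nu^{\beta_\tau+\delta}|k|}{\lambda}\lesssim\nu^{\delta+\beta_\tau-\frac13}k_*^{1+\frac{2\tau}3}=\nu^{\delta+\frac23-\frac29(1-\beta_\tau)(\tau+6)}\le\nu^\delta,
\]
because $1-\beta_\tau\le3/(\tau+6)$. By \eqref{eq:m3}, the source has norm $\lesssim k_*\|g_k\|_{H^1}$. For small $\nu$, Duhamel's formula and Gronwall's lemma therefore give
\[
 \|q_k(t)\|_{L^2}\lesssim\e^{-\nu t}\|q_k(0)\|_{L^2}+k_*\int_0^t\e^{-\nu(t-t')}\|g_k\|_{H^1}\,dt' .
\]
Now \eqref{eq:qk} follows from the Cauchy--Schwarz inequality and $k_*^2\le\nu^{-1}$.

\emph{Step 2: closing the estimate.} Fix $t_1$ in the interval of existence, put $\varepsilon_0=\|r(0)\|_{H^2}$, and let
\[
 Y=\sup_{[0,t_1]}\Big(\|\bar r\|_{H^2}+\e^{\nu t/4}\|r_{\neq}\|_{H^2}\Big).
\]
Since $\bar r\cdot\nabla\bar r=0$, we have $\|g\|_{H^1}\lesssim\|r\|_{H^2}\|r_{\neq}\|_{H^2}\lesssim\e^{-\nu t/4}Y^2$. Summing \eqref{eq:qk} over $k$ gives
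\[
 \e^{\nu t/2}\|r_3\|_{L^2}^2\le\e^{\nu t/2}\|q\|_{L^2}^2\lesssim\varepsilon_0^2+\nu^{-3}Y^4 .
\]
As $r\cdot\nabla V=r_3\partial_yV$, the $L^2$ energy estimate for $r_{\neq}$ reads
\[
 \frac{d}{dt}\|r_{\neq}\|_{L^2}^2+\nu\|r_{\neq}\|_{L^2}^2\lesssim\nu^{-1}\big(\|r_3\|_{L^2}^2+\|g\|_{L^2}^2\big).
\]
Hence $\e^{\nu t/2}\|r_{\neq}\|_{L^2}^2\lesssim\nu^{-2}\varepsilon_0^2+\nu^{-5}Y^4$, and Lemma~\ref{l:upgrade} gives
\[
 \e^{\nu t/2}\|r_{\neq}\|_{H^2}^2\lesssim\nu^{-7}\varepsilon_0^2+\nu^{-10}Y^4 .
\]
The first two components of the average solve
\begin{equation}\label{eq:mean}
 \partial_t\bar r-\nu\partial_y^2\bar r=-\partial_y\overline{r_3\,r_{\neq}} .
\end{equation}
Thus $\frac{d}{dt}\|\bar r\|_{H^2}^2\lesssim\nu^{-1}\|r_{\neq}\|_{H^2}^4$, and so $\|\bar r\|_{H^2}^2\lesssim\varepsilon_0^2+\nu^{-2}Y^4$. Altogether,
\[
 Y\lesssim\nu^{-7/2}\varepsilon_0+\nu^{-5}Y^2 .
\]
Now $Y$ is continuous in $t_1$, it is at most $2\varepsilon_0$ for $t_1=0$, and $\nu^{-17/2}\varepsilon_0\le\nu^{1/2}$. For small $\nu$ it follows that $Y\le C\nu^{-7/2}\varepsilon_0\le\nu^{-4}\varepsilon_0$ for all $t_1$. Hence the solution is global.

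Finally, by the same energy estimate for \eqref{eq:mean}, $\bar r(t)$ differs from the heat evolution of $\bar r(t_0)$ by an amount which tends to zero in $H^2$ as $t_0\to\infty$, uniformly in $t\ge t_0$. That heat evolution tends to zero in $H^2$ as $t\to\infty$. Therefore $r(t)\to0$ in $H^2$.
\end{proof}

We can now state the first main result.

\begin{theorem}[Stability of Couette flow in Diophantine directions]\label{thm:main}
Let $\tau\ge1$, $c_0>0$, $\beta\in(\beta_\tau,1)$ and $m\in\mathbb N$, and let $T$ be as in \eqref{eq:param}. There are $s\in\mathbb N$, $C<\infty$ and $\nu_0>0$, depending only on $\tau,c_0,\beta,m$, with the following property. Let $0<\nu\le\nu_0$, let $\omega$ satisfy \eqref{eq:dioph} for $0<|k|\le\nu^{-1/9}$, and let $u_0$ be divergence-free with
\[
 \|u_0\|_{H^s}\le\nu^\beta .
\]
Then the solution of \eqref{eq:NS} is global and smooth for $t>0$. It satisfies
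\begin{align}
 \|u(t)\|_{L^2}+\|u(t)\|_{L^\infty}&\le C\|u_0\|_{H^s}&&\text{for }t\ge0,\label{eq:stab}\\
 \|u_{\neq}(t)\|_{H^2}&\le\nu^m\e^{-\nu(t-T)/4}\|u_0\|_{H^s}&&\text{for }t\ge T,\label{eq:relax}
\end{align}
and $u(t)\to0$ in $H^2$ as $t\to\infty$.
\end{theorem}

\noindent
The proof divides the work between regularity and mixing. For the frequencies retained in Proposition~\ref{prop:approx} the divisors $\omega\cdot k$ are not too small, and these modes are mixed and dissipated by time $T$. Higher frequencies may be almost resonant and may undergo lift-up. But they start with size $\nu^M$, and Propositions~\ref{prop:local} and~\ref{prop:shear} show that they grow only by a power of $\nu^{-1}$ which does not depend on $M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M=m+13$, let $s$ be an integer as in Proposition~\ref{prop:approx}, and take $\varepsilon$, $v$, $\mathcal R$, $a$ and $L$ from that proposition. By property (i) and \eqref{eq:param},
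\[
 L^2T^2\log(2+T)\|a\|_{L^1}\lesssim\nu^{\beta-\frac23-7\delta}\le\nu^{3\delta}.
\]
So for small $\nu$ condition \eqref{eq:small} holds, and $\|v\|_{W^{2,\infty}}\lesssim(LT)^2\|a\|_{L^1}\le1$ on $[0,T]$.

\emph{The interval $[0,T]$.} The difference $r=u-v$ solves \eqref{eq:lin} with $V=U+v$ and $g=-r\cdot\nabla r-\mathcal R$. For $t_1\le T$ in the interval of existence put $Y=\sup_{[0,t_1]}\|r\|_{H^2}$. By property (ii),
\[
 \|r(0)\|_{H^2}\lesssim\nu^M\varepsilon,\qquad\sup_{[0,t_1]}\|g\|_{H^1}\lesssim\nu^M\varepsilon+Y^2 .
\]
Since $T^2\le\nu^{-1}$, Proposition~\ref{prop:local} gives $\sup_{[0,t_1]}\|r\|_{L^2}\lesssim\nu^{-1}(\nu^M\varepsilon+Y^2)$. Lemma~\ref{l:upgrade} then gives
\[
 Y\lesssim\nu^{-4}\big(\nu^M\varepsilon+Y^2\big).
\]
As $M>8$, a continuity argument shows that $u$ exists on $[0,T]$ and that
\begin{equation}\label{eq:phase1}
 \sup_{[0,T]}\|u-v\|_{H^2}\lesssim\nu^{M-4}\varepsilon .
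\end{equation}

\emph{The interval $[T,\infty)$.} Let $b$ solve $\partial_tb=\nu\partial_y^2b$ for $t\ge T$ with $b(T)=\bar v(T)$. By property (i) and the maximum principle,
\[
 \|b(t)\|_{W^{2,\infty}}\lesssim L^2\|a\|_{L^1}\lesssim\nu^{\beta-4\delta}=\nu^{\beta_\tau+6\delta}.
\]
By \eqref{eq:phase1} and property (ii), $\|u(T)-b(T)\|_{H^2}\lesssim\nu^{m+9}\varepsilon$. For small $\nu$ we may thus apply case (a) of Proposition~\ref{prop:shear}, with $T$ as the initial time, to $r=u-b$. We find that $u$ is global and that
\[
 \|\bar u(t)-b(t)\|_{H^2}+\e^{\nu(t-T)/4}\|u_{\neq}(t)\|_{H^2}\le C\nu^{m+5}\varepsilon\le\nu^m\varepsilon .
\]
This proves \eqref{eq:relax}. The bound \eqref{eq:stab} follows from this estimate, \eqref{eq:phase1} and property (iii), since the heat flow is a contraction in $L^2$ and in $L^\infty$. Both $b$ and $u-b$ tend to zero in $H^2$.
\end{proof}

\begin{remarks*}$ $
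\begin{enumerate}[(i)]
\item Theorem~\ref{thm:main} and Proposition~\ref{prop:growth} together give a characterisation. The bound \eqref{eq:stab} holds for all small $\nu$, with some $\beta<1$ and some $s$ and $C$, if and only if $\omega$ is Diophantine.
\item The exponent $\frac23$ comes from the factor $T^2$ in \eqref{eq:small}. We do not know whether it is optimal. Our $s$ is large, and tends to infinity as $\beta\searrow\beta_\tau$.
\end{enumerate}
\end{remarks*}

We finally return to unit viscosity and large data. Fix $\chi\in C_c^\infty(\R)$ with $\chi(y)=y$ for $|y|\le1$ and $|\chi'|\le1$.

\begin{theorem}[Prevention of blowup for the Navier--Stokes equations]\label{thm:large}
Let $\omega$ be Diophantine of exponent $\tau$, let $\beta\in(\beta_\tau,1)$, and take $s$ and $\nu_0$ from Theorem~\ref{thm:main} with $m=1$. Let $w_0\in H^s(\T^2\times\R)$ be any divergence-free field, and let
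\[
 A\ge\max\Big\{\nu_0^{-1},\ \|w_0\|_{H^s}^{1/(1-\beta)}\Big\}.
\]
Then the following holds for the unforced Navier--Stokes equations with unit viscosity.
\begin{enumerate}[(i)]
\item The datum $Ay\,\omega+w_0$ has a global solution $AU+w$, smooth for $t>0$, and $w(t)\to0$ in $H^2$.
\item Suppose in addition that $y\,\partial^\alpha w_0\in L^2$ for $|\alpha|\le2$. Then for all sufficiently large $H$ the finite energy datum $AH\chi(y/H)\,\omega+w_0$ has a global solution, smooth for $t>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\nu=A^{-1}$ and $u_0=\nu w_0$, so that $\|u_0\|_{H^s}\le\nu^\beta$. Part (i) is Theorem~\ref{thm:main} after the rescaling \eqref{eq:NSA}. For (ii) we stay in the variables of \eqref{eq:NS}. Let $u$ be the solution from Theorem~\ref{thm:main}, and choose $t_1$ with $\|u(t_1)\|_{H^2}\le\frac12\nu^9$. In the rest of the proof constants may depend on $\nu$, $u$ and $t_1$, but not on $H$.

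\emph{Step 1: decay in $y$.} We claim that $\la y\ra\partial^\alpha u\in L^\infty(0,t_1;L^2)$ for $|\alpha|\le2$. Let $\varphi(y)=\la y\ra/(1+\la y\ra/R)$, which is bounded and satisfies $|\varphi'|\le1$. The pressure is bounded in $H^2$ on $[0,t_1]$, because $\bar p=-\overline{u_3^2}$ and $\Delta p=-2\omega\cdot\nabla u_3-\nabla\cdot(u\cdot\nabla u)$. We apply $\partial^\alpha$ to \eqref{eq:NS}, test with $\varphi^2\partial^\alpha u$, and set $Z=\sum_{|\alpha|\le2}\|\varphi\partial^\alpha u\|_{L^2}^2$. The pressure contributes $2\int\varphi\varphi'\partial^\alpha p\,\partial^\alpha u_3\le CZ^{1/2}$. The viscous term contributes at most $2\nu\|\nabla\partial^\alpha u\|_{L^2}Z^{1/2}$. The other terms contribute at most $C(1+\|u\|_{W^{3,\infty}})Z$. Hence $Z'\le C(1+Z)$ uniformly in $R$, and the claim follows as $R\to\infty$.

\emph{Step 2: comparison on $[0,t_1]$.} Let $U_H(t,y)$ solve $\partial_tU_H=\nu\partial_y^2U_H$ with datum $H\chi(y/H)\omega$. Then
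\[
 \|\partial_yU_H\|_{L^\infty}\le1,\qquad\|\partial_y^2U_H\|_{L^\infty}\le C/H\qquad(t\ge0).
\]
On $[0,t_1]$ we also have $|U_H|\le C\la y\ra$, and $U_H\to U$, $\partial_yU_H\to\omega$ pointwise as $H\to\infty$. Write the solution with datum $U_H(0)+u_0$ as $U_H+u+r$. Then $r(0)=0$, and $r$ solves \eqref{eq:lin} with $V=U_H+u$ and $g=-r\cdot\nabla r-g_H$, where
\[
 g_H=(U_H-U)\cdot\nabla u+u_3\,\partial_y(U_H-U).
\]
By Step 1 and dominated convergence, $g_H\to0$ in $L^2(0,t_1;H^1)$. Lemma~\ref{l:upgrade} gives
\[
 \frac{d}{dt}\|r\|_{H^2}^2\le C\big(\|r\|_{H^2}^2+\|r\|_{H^2}^4+\|g_H\|_{H^1}^2\big).
\]
For large $H$ the solution therefore exists on $[0,t_1]$, and $\|u(t_1)+r(t_1)\|_{H^2}\le\nu^9$. We may also assume $\|\partial_y^2U_H\|_{L^\infty}\le\nu/4$. Case (b) of Proposition~\ref{prop:shear}, with initial time $t_1$, shows that the solution is global.
\end{proof}

\appendix
\section{Growth in the remaining directions}\label{app:growth}
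If $\omega$ is not Diophantine, the classical lift-up mechanism~\cite{EP} amplifies perturbations of size almost $\nu$ to size almost one, at least along a sequence of viscosities.

\begin{proposition}\label{prop:growth}
Suppose that $\omega$ is not Diophantine of any exponent. Let $\beta<1$, $\theta>0$ and $s\in\mathbb N$. Then there are arbitrarily small $\nu$ and smooth divergence-free data with $\|u_0\|_{H^s}\le\nu^\beta$ such that the solution of \eqref{eq:NS} satisfies $\|u(t)\|_{L^2}\ge\nu^\theta$ at some time $t$ in its interval of existence.
\end{proposition}
\begin{proof}
Choose $n$ with $(s+\frac12)/n<1-\beta$ and $\frac{3}{2n}<\theta$. There are arbitrarily large $k\in\Z^2$ with $|\omega\cdot k|\le|k|^{-n}$. For such $k$ put $\nu=|k|^{-n}$ and
\[
 \sigma=\frac{\omega\cdot k}{\nu|k|^3},\qquad d=\frac{\omega\cdot k^\perp}{|k|},
\]
so that $|\sigma|\le1$ and $\frac12\le|d|\le1$. In the variables $t'=\nu|k|^2t$, $z=k\cdot x\in\T$ and $y'=|k|y$ we look for a solution of the form
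\[
 u=\nu|k|\Big(W_1\frac{k}{|k|},\,W_2\Big)+\frac{\phi}{|k|}\Big(\frac{k^\perp}{|k|},\,0\Big).
\]
With $\mathcal D=\partial_{t'}+\sigma y'\partial_z$, equation \eqref{eq:NS} becomes the following system on $\T\times\R$:
\begin{align*}
 \mathcal DW+\sigma(W_2,0)+W\cdot\nabla W+\nabla P&=\Delta W,\qquad\nabla\cdot W=0,\\
 \mathcal D\phi+W\cdot\nabla\phi+d\,W_2&=\Delta\phi .
\end{align*}
We take $\phi(0)=0$ and a fixed divergence-free $W(0)\in C_c^\infty$ with $W_2(0)\not\equiv0$. By the $H^4$ energy estimates there is a time interval, independent of $k$, on which $\|W\|_{H^4}\lesssim1$ and $\|\phi\|_{H^4}\lesssim t'$. The equations then give $\|\mathcal DW\|_{L^2}\lesssim1$ and $\|\mathcal D\phi+dW_2\|_{L^2}\lesssim t'$. Integrating along the characteristics of $\mathcal D$, we obtain
\[
 \|\phi(t')\|_{L^2}\ge\tfrac12t'\|W_2(0)\|_{L^2}-Ct'^2 .
\]
So $\|\phi(t')\|_{L^2}\gtrsim1$ at a small time $t'$ independent of $k$. In the original variables,
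\[
 \|u_0\|_{H^s}\lesssim\nu|k|^{s+\frac12}=\nu^{1-(s+\frac12)/n},\qquad\|u(t)\|_{L^2}\gtrsim|k|^{-\frac32}=\nu^{\frac3{2n}} .
\]
For large $|k|$ these bounds imply the claim.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ag} A.~Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise, arXiv:2607.15140.
\bibitem{ABL} A.~Agresti, F.~Butori and E.~Luongo, Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier--Stokes equations, arXiv:2606.28575.
\bibitem{BMN} A.~Babin, A.~Mahalov and B.~Nicolaenko, Global regularity of 3D rotating Navier--Stokes equations for resonant domains, \emph{Indiana Univ. Math. J.} 48 (1999).
\bibitem{BT} D.~Barkley and L.~S.~Tuckerman, Computational study of turbulent laminar patterns in Couette flow, \emph{Phys. Rev. Lett.} 94 (2005).
\bibitem{BGM} J.~Bedrossian, P.~Germain and N.~Masmoudi, On the stability threshold for the 3D Couette flow in Sobolev regularity, \emph{Ann. of Math.} 185 (2017).
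\bibitem{BGM1} J.~Bedrossian, P.~Germain and N.~Masmoudi, Dynamics near the subcritical transition of the 3D Couette flow I: Below threshold case, \emph{Mem. Amer. Math. Soc.} 266 (2020).
\bibitem{BGM2} J.~Bedrossian, P.~Germain and N.~Masmoudi, Dynamics near the subcritical transition of the 3D Couette flow II: Above threshold case, \emph{Mem. Amer. Math. Soc.} 279 (2022).
\bibitem{BH} J.~Bedrossian and S.~He, Suppression of blow-up in Patlak--Keller--Segel via shear flows, \emph{SIAM J. Math. Anal.} 49 (2017); erratum, 50 (2018).
\bibitem{CWZ} Q.~Chen, D.~Wei and Z.~Zhang, Transition threshold for the 3D Couette flow in a finite channel, \emph{Mem. Amer. Math. Soc.} 296 (2024).
\bibitem{CKRZ} P.~Constantin, A.~Kiselev, L.~Ryzhik and A.~Zlato\v{s}, Diffusion and mixing in fluid flow, \emph{Ann. of Math.} 168 (2008).
\bibitem{CDW} M.~Coti Zelati, A.~Del Zotto and K.~Widmayer, Stability of viscous three-dimensional stratified Couette flow via dispersion and mixing, preprint (2024).
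\bibitem{EP} T.~Ellingsen and E.~Palm, Stability of linear flow, \emph{Phys. Fluids} 18 (1975).
\bibitem{FHLN} F.~Flandoli, M.~Hofmanov\'a, D.~Luo and T.~Nilssen, Global well-posedness of the 3D Navier--Stokes equations perturbed by a deterministic vector field, \emph{Ann. Appl. Probab.} 32 (2022).
\bibitem{FL} F.~Flandoli and D.~Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations, \emph{Probab. Theory Related Fields} 180 (2021).
\bibitem{Gr} E.~Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{HR} K.~Hopf and J.~L.~Rodrigo, Aggregation equations with fractional diffusion: preventing concentration by mixing, \emph{Commun. Math. Sci.} 16 (2018).
\bibitem{KX} A.~Kiselev and X.~Xu, Suppression of chemotactic explosion by mixing, \emph{Arch. Ration. Mech. Anal.} 222 (2016).
\bibitem{LLS} J.~Li, Y.~Li and H.-Y.~Sun, Quantitative global regularity for Navier--Stokes equations with odd viscosity on the cubic three-torus, arXiv:2611.12862.
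\bibitem{Liss} K.~Liss, On the Sobolev stability threshold of 3D Couette flow in a uniform magnetic field, \emph{Comm. Math. Phys.} 377 (2020).
\bibitem{TTRD} L.~N.~Trefethen, A.~E.~Trefethen, S.~C.~Reddy and T.~A.~Driscoll, Hydrodynamic stability without eigenvalues, \emph{Science} 261 (1993).
\bibitem{WZ} D.~Wei and Z.~Zhang, Transition threshold for the 3D Couette flow in Sobolev space, \emph{Comm. Pure Appl. Math.} 74 (2021).
\end{thebibliography}

\end{document}
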